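\documentclass{amsart}
\usepackage{hyperref, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{theorem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\calO}{\mathcal{O}}

\DeclareMathOperator{\rank}{rank}

\begin{document}


\title{Special divisors and the Weil bound over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a curve of genus $g$ over a field of prime order $p$ has fewer than $p+2+\sqrt{p}+(2\sqrt{p}-1)g$ rational points. This improves Serre's form of the Weil bound by an amount linear in $g$. For most $p$, it shows that a curve attaining Serre's bound has genus at most about $\sqrt{p}$, whereas Ihara's argument allows genus up to about $p/2$.
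The main step is to prove that over a prime field, the St\"ohr--Voloch bound for classical linear series holds for every linear series over the algebraic closure. We then apply this to the series provided by Brill--Noether theory.
\end{abstract}

\maketitle

\section{Introduction}

Kedlaya's solution of the relative class number one problem for function fields \cite{part1, part2, part3} comes down to deciding which of certain extreme Weil polynomials belong to curves. The same question governs the maximum number $N_q(g)$ of rational points on a curve of genus $g$ over $\FF_q$. In both problems one first applies numerical conditions: the Riemann hypothesis, the integrality of the Frobenius eigenvalues, and the nonnegativity of the place counts. The surviving polynomials are then treated case by case, using the geometry of covers or polarizations \cite{howe, howe-lauter}.
Our main result is a geometric obstruction which applies to all curves over a prime field and does not follow from the numerical conditions.

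\begin{theorem} \label{T:main}
Let $p$ be a prime and let $C$ be a curve of genus $g$ over $\FF_p$. Then
\begin{equation} \label{eq:main}
\#C(\FF_p) < p + 2 + \sqrt{p} + (2\sqrt{p}-1)g.
\end{equation}
More precisely, for every positive integer $n$,
\begin{equation} \label{eq:main precise}
\#C(\FF_p) \leq p + 1 + \left(n + \frac{p}{n}\right) g - \left(1 + \frac{p}{n}\right) \left\lfloor \frac{g}{n+1} \right\rfloor.
\end{equation}
\end{theorem}

To compare this with earlier bounds, we fix some notation. Curves are smooth, projective, and geometrically irreducible. We put
\[
m = \lfloor 2\sqrt{p} \rfloor, \qquad \theta_p = m + 1 - 2\sqrt{p} \in (0,1).
\]
Serre's refinement \cite{serre} of the Weil bound is $\#C(\FF_p) \leq p+1+mg$, and the difference between the two sides is the \emph{defect} of $C$. The nonnegativity of place counts, exploited by Ihara \cite{ihara} and Oesterl\'e, only takes effect for $g > (p-\sqrt{p})/2$ (see Remark~\ref{R:numerical}). The same goes for the recent refinement of Hallouin--Moustrou--Perret \cite{hmp}. Below this threshold, improvements over prime fields are known for special families, such as hyperelliptic curves \cite{stark} and Fermat curves \cite{garcia-voloch}, but we know of no earlier bound for arbitrary curves that gains a multiple of $g$.

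Theorem~\ref{T:main} says that the defect of every curve exceeds $\theta_p g - \sqrt{p} - 1$. In particular, Serre's bound can be attained only when $g < (\sqrt{p}+1)/\theta_p$. The same restriction holds for a function field whose quadratic constant extension has the smallest relative class number permitted by its genus (Corollary~\ref{C:relative}).

We deduce Theorem~\ref{T:main} from the following statement. As usual, a $g^n_d$ is a pair $(L,V)$ in which $L$ is a line bundle of degree $d$ and $V \subseteq H^0(L)$ is a subspace of dimension $n+1$.

\begin{theorem} \label{T:linear series}
Let $p$ be a prime and let $C$ be a curve of genus $g$ over $\FF_p$. If the base extension of $C$ to $\overline{\FF}_p$ admits a $g^n_d$ with $n \geq 1$, then
\begin{equation} \label{eq:linear series}
\#C(\FF_p) \leq (n-1)(g-1) + \frac{(p+n)d}{n}.
\end{equation}
\end{theorem}

The inequality \eqref{eq:linear series} is due to St\"ohr and Voloch \cite{stohr-voloch}, who proved it over any finite field for a series which is defined over that field and is Frobenius classical. What is new is that over a prime field both hypotheses can be dropped. This matters because the best series that one can guarantee on an arbitrary curve are only known to exist over the algebraic closure. The argument has three steps.
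\begin{itemize}
\item
We replace the given series by one which is at least as good and whose kernel bundle is semistable (Lemma~\ref{L:semistable}).
\item
We show that the Frobenius pullback of the kernel bundle maps nontrivially to $L$, with a zero at each rational point (Lemma~\ref{L:zeros}). A Wronskian then bounds the number of zeros (Lemma~\ref{L:wronskian}); only here do we need the field to be prime.
\item
We apply the result to the special divisors of Kleiman--Laksov (Lemma~\ref{L:existence}). A nonspecial series gives \eqref{eq:main precise} without its last term, which for $n$ near $\sqrt{p}$ is essentially the Weil bound. Each unit of speciality saves $1+p/n$.
\end{itemize}

The gain is already visible for small $p$ and $g$. We lower several record upper bounds for $N_p(g)$, in one case by $20$ (Table~\ref{table:bounds}), and we show that $N_{13}(6) = 50$ (Lemma~\ref{L:genus 6}), so that \eqref{eq:main precise} is sometimes sharp.

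The method has limits. Both theorems become false if $p$ is replaced by an arbitrary prime power (Remark~\ref{R:prime power}). Moreover, once $g$ is appreciably larger than $p/2$, Ihara's bound is stronger than ours. We therefore obtain nothing new about the asymptotic constant $\limsup_{g \to \infty} N_p(g)/g$. None of the arguments requires machine computation.

\section{Numerical data}
\label{sec:numerical data}

\begin{definition}
For positive integers $n$ and $d$, write
\[
B(n,d) = (n-1)(g-1) + \frac{(p+n)d}{n}, \qquad d_n = g + n - \left\lfloor \frac{g}{n+1} \right\rfloor.
\]
On expanding, one finds that the right side of \eqref{eq:main precise} equals $B(n,d_n)$.
\end{definition}

Table~\ref{table:bounds} compares $\lfloor B(n,d_n) \rfloor$ with the bounds of Serre, Ihara, and Hallouin--Moustrou--Perret. According to \cite[Table~1]{hmp}, the last of these was the best known upper bound in each of the first seven rows when that paper was written. The remaining rows have $g \leq (p-\sqrt{p})/2$, and there we compare only with Serre's bound.

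\begin{table}[ht]
\begin{tabular}{c|c||c|c|c||c|c}
$p$ & $g$ & Serre & Ihara & \cite{hmp} & $(n,d_n)$ & Theorem~\ref{T:main} \\
\hline
$19$ & $12$ & $116$ & $112$ & $111$ & $(3,12)$ & $110$ \\
$59$ & $32$ & $540$ & $524$ & $523$ & $(7,35)$ & $516$ \\
$67$ & $36$ & $644$ & $627$ & $626$ & $(8,40)$ & $620$ \\
$73$ & $35$ & $669$ & $659$ & $658$ & $(7,38)$ & $638$ \\
$73$ & $38$ & $720$ & $696$ & $695$ & $(8,42)$ & $684$ \\
$83$ & $43$ & $858$ & $837$ & $836$ & $(9,48)$ & $826$ \\
$83$ & $44$ & $876$ & $850$ & $849$ & $(9,49)$ & $844$ \\
\hline
$37$ & $12$ & $182$ & & & $(5,15)$ & $170$ \\
$67$ & $24$ & $452$ & & & $(7,28)$ & $434$ \\
$83$ & $36$ & $732$ & & & $(8,40)$ & $700$ \\
$97$ & $40$ & $858$ & & & $(9,45)$ & $842$
\end{tabular}
\medskip
\caption{Upper bounds for $N_p(g)$.}
\label{table:bounds}
\end{table}

\begin{remark} \label{R:numerical}
We check that the numerical conditions cannot improve Serre's bound when $p \geq 7$ and $g \leq (p-\sqrt{p})/2$. By Deuring's theorem, $(T^2+mT+p)^g$ is the Weil polynomial of a power of an elliptic curve. Let $a_i$ be the number of degree-$i$ places which it predicts. Then $a_1 = p+1+mg$ and
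\[
2a_2 = p^2 - p - g(m^2+m-2p) \geq p^2-p-2g(p+\sqrt{p}) \geq 0.
\]
For $i \geq 3$, we use the estimate $ia_i > p^i - (6g+3)p^{i/2}$ of \cite[Lemma~2.1(i)]{ehkpwz}, whose proof involves only the absolute values of the roots. Since $6g+3 \leq p^{3/2}$, this gives $a_i > 0$.
\end{remark}

\section{Kernel bundles}
\label{sec:kernel}

\begin{definition}
From now on, let $C$ be a curve of genus $g$ over $\FF_p$, put $k = \overline{\FF}_p$, and let $X$ be the base extension of $C$ to $k$. All bundles and linear series are taken on $X$; they need not descend to $C$.

A \emph{subbundle} of a vector bundle is a subsheaf with locally free quotient. The \emph{slope} of a nonzero vector bundle $M$ is $\mu(M) = \deg(M)/\rank(M)$. We say that $M$ is \emph{semistable} if every nonzero subbundle has slope at most $\mu(M)$, or equivalently if every nonzero locally free quotient has slope at least $\mu(M)$.
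\end{definition}

\begin{definition}
Let $(L,V)$ be a base-point-free $g^n_d$ with $n \geq 1$, so that $d > 0$. Its \emph{kernel bundle} $M$ is defined by the exact sequence
\begin{equation} \label{eq:kernel}
0 \to M \to V \otimes_k \calO_X \to L \to 0.
\end{equation}
It has rank $n$ and degree $-d$, and its fiber at $x \in X(k)$ consists of the sections in $V$ which vanish at $x$. Since $V \to H^0(L)$ is injective, $H^0(M) = 0$.
\end{definition}

The following lemma takes the place of a classicality hypothesis. Passing from a destabilizing subbundle to a smaller linear series is a familiar device in the study of kernel bundles; compare \cite{butler}.

\begin{lemma} \label{L:semistable}
Suppose that $X$ admits a $g^n_d$ with $n \geq 1$. Then $X$ admits a base-point-free $g^r_e$ with semistable kernel bundle such that
\[
1 \leq r \leq n, \qquad \frac{e}{r} \leq \frac{d}{n}.
\]
\end{lemma}
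\begin{proof}
Removing base points lowers the degree, so we may assume that the given series $(L,V)$ has none. Let $M$ be its kernel bundle. Subbundles of $M$ have rank at most $n$ and, being contained in a trivial bundle, degree at most $0$. We may thus choose a nonzero subbundle $M' \subseteq M$ of maximal slope. Then $M'$ is semistable. If it has rank $r$ and degree $-e$, then $\mu(M') \geq \mu(M)$ gives $e/r \leq d/n$.

It remains to exhibit $M'$ as a kernel bundle. Identify $\PP^n$ with the space of lines in $V$. The lines contained in some fiber of $M'$ form the image of a $\PP^{r-1}$-bundle over $X$, and hence a closed subset of dimension at most $r$. As $k$ is algebraically closed, some linear subspace of $\PP^n$ of dimension $n-r-1$ misses this subset (take the empty subspace if $r=n$). In other words, there is a subspace $V_0 \subset V$ of dimension $n-r$ which meets every fiber of $M'$ in $0$.

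Put $V' = V/V_0$, so that $\dim V' = r+1$. The map $M' \to V' \otimes_k \calO_X$ is injective on every fiber, so its cokernel is a line bundle $L'$ of degree $e$ generated by $V'$. The kernel of $V' \to H^0(L')$ is $H^0(M') \subseteq H^0(M) = 0$. Hence $(L',V')$ is a base-point-free $g^r_e$ with kernel bundle $M'$.
\end{proof}

\section{Frobenius pullbacks}
\label{sec:frobenius}

\begin{definition}
Let $\Phi\colon X \to X$ be the base extension to $k$ of the Frobenius endomorphism of $C$. This is a finite flat $k$-morphism of degree $p$ and a homeomorphism. Its fixed points in $X(k)$ are the points of $C(\FF_p)$; let $S$ be the reduced divisor formed by them.

Put $K = k(X)$. The subfield $\Phi^* K$ is generated by $k$ and the $p$-th powers in $\FF_p(C)$, so it equals $K^p$. For any separating element $t \in K$, we therefore have
\begin{equation} \label{eq:constants}
\Phi^* K = \ker(d/dt\colon K \to K).
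\end{equation}
\end{definition}

Since $\Phi$ is $k$-linear, it pulls back $V \otimes_k \calO_X$ to itself for every $k$-vector space $V$. This is why the field of definition of a linear series plays no role in the next lemma.

\begin{lemma} \label{L:zeros}
Let $(L,V)$ be a base-point-free $g^n_d$ with $n \geq 1$ and with kernel bundle $M$. Then there exists a nonzero morphism $\Phi^* M \to L(-S)$.
\end{lemma}
\begin{proof}
Pulling back \eqref{eq:kernel} exhibits $\Phi^* M$ as a subbundle of $V \otimes_k \calO_X$, whose fiber at $x$ consists of the sections in $V$ vanishing at $\Phi(x)$. Let $\sigma$ be the composition
\[
\Phi^* M \to V \otimes_k \calO_X \to L.
\]
On the fiber at $x$, this map evaluates at $x$ a section which vanishes at $\Phi(x)$. It is thus zero on that fiber whenever $\Phi(x) = x$, and so $\sigma$ factors through $L(-S)$.

If $\sigma$ were identically zero, then $\Phi^* M$ would be contained in $M$. As both are subbundles of $V \otimes_k \calO_X$ of rank $n$, they would be equal. However, their degrees are $-pd$ and $-d$, and $d > 0$.
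\end{proof}

In the other direction, we have the standard bound on the instability of a Frobenius pullback, as found in the work of Sun \cite{sun} and Joshi--Pauly \cite{joshi-pauly}. We include a proof of the case we need.

\begin{lemma} \label{L:wronskian}
Suppose that $g \geq 1$. Let $M$ be a semistable bundle of rank $n$ and let $A$ be a line bundle. If there exists a nonzero morphism $\Phi^* M \to A$, then
\begin{equation} \label{eq:wronskian}
p\,\mu(M) \leq \deg(A) + (n-1)(g-1).
\end{equation}
\end{lemma}
\begin{proof}
Let $E$ be the image of the adjoint morphism $M \to \Phi_* A$. It is locally free of some rank $r$ with $1 \leq r \leq n$, and $\mu(E) \geq \mu(M)$ by semistability. We construct a nonzero morphism of line bundles
\begin{equation} \label{eq:wronskian map}
\Phi^* \det(E) \to A^{\otimes r} \otimes \Omega_X^{\otimes r(r-1)/2}.
\end{equation}

Take an open set $U$ small enough that on $\Phi^{-1}(U)$, the bundle $A$ has a generator $a$ and $\Omega_X$ has a generator of the form $dt$. Put $\partial = d/dt$. Sections of $E$ over $U$ have the form $fa$ with $f$ regular on $\Phi^{-1}(U)$, and we set
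\[
W(f_1 a, \dots, f_r a) = \det\bigl(\partial^i f_j\bigr)_{0 \leq i < r,\ 1 \leq j \leq r} \cdot a^{\otimes r} \otimes (dt)^{\otimes r(r-1)/2}.
\]
If we replace $a$ by $ua$ and $t$ by $t'$, then the matrix is multiplied on the left by a lower triangular matrix with diagonal entries $u^{-1}(dt/dt')^i$ for $0 \leq i < r$. Hence $W$ is independent of these choices. It is alternating, and it is $\calO_X(U)$-multilinear because $c \in \calO_X(U)$ acts as multiplication by $\Phi^* c$, which $\partial$ kills. By adjunction, $W$ defines the morphism \eqref{eq:wronskian map}.

To see that this morphism is nonzero, let $f_1 a, \dots, f_r a$ be a basis of the generic fiber of $E$. Then $f_1,\dots,f_r$ are linearly independent over $\Phi^* K$. Suppose that their Wronskian vanishes, and let $s$ be the least index for which the Wronskian of $f_1,\dots,f_s$ vanishes. Then $s \geq 2$, and there exist $c_1,\dots,c_{s-1} \in K$ such that
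\[
\partial^i f_s = \sum_{j<s} c_j \partial^i f_j \qquad (0 \leq i \leq s-1).
\]
Differentiating each equation but the last and subtracting the next one gives
\[
\sum_{j<s} (\partial c_j)\, \partial^i f_j = 0 \qquad (0 \leq i \leq s-2).
\]
By the minimality of $s$, every $\partial c_j$ is zero. By \eqref{eq:constants}, the relation $f_s = \sum_{j<s} c_j f_j$ then has coefficients in $\Phi^* K$, a contradiction.

Comparing degrees in \eqref{eq:wronskian map} now yields $p \deg(E) \leq r \deg(A) + r(r-1)(g-1)$. Dividing by $r$ and using $g \geq 1$, we obtain
\[
p\,\mu(M) \leq p\,\mu(E) \leq \deg(A) + (r-1)(g-1) \leq \deg(A) + (n-1)(g-1). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:linear series}]
If $g=0$, then $d \geq n$ and so $B(n,d) \geq p+1 = \#C(\FF_p)$.

If $g \geq 1$, let $(L,V)$ be the $g^r_e$ given by Lemma~\ref{L:semistable}. Its kernel bundle is semistable of rank $r$ and slope $-e/r$. By Lemma~\ref{L:zeros}, we may apply Lemma~\ref{L:wronskian} with $A = L(-S)$ to get
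\[
-\frac{pe}{r} \leq e - \#C(\FF_p) + (r-1)(g-1).
\]
Since $r \leq n$ and $0 < e/r \leq d/n$, it follows that
\[
\#C(\FF_p) \leq (r-1)(g-1) + (p+r)\frac{e}{r} \leq (n-1)(g-1) + (p+n)\frac{d}{n}. \qedhere
\]
\end{proof}

\begin{remark} \label{R:prime power}
Over $\FF_q$ with $q$ not prime, Lemma~\ref{L:semistable} and Lemma~\ref{L:zeros} remain valid, but \eqref{eq:constants} fails because $\Phi^* K = K^q$. The theorems fail as well. The Klein quartic has $24$ points over $\FF_8$, while \eqref{eq:linear series} for its $g^2_4$ would allow $22$. The Hermitian curve over $\FF_{r^2}$ attains the Weil bound in genus $r(r-1)/2$, which violates the analogue of \eqref{eq:main} for $r \geq 4$.
\end{remark}

\section{Special divisors}
\label{sec:special}

We now supply the linear series. We use the existence theorem of Kleiman--Laksov \cite{kleiman-laksov1, kleiman-laksov2}, also due to Kempf, which holds in every characteristic: if $n, j \geq 0$ are integers with $(n+1)j \leq g$, then every curve of genus $g$ over an algebraically closed field carries a line bundle $L$ of degree $g+n-j$ with $\dim H^0(L) \geq n+1$.

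\begin{lemma} \label{L:existence}
For every positive integer $n$, the curve $X$ admits a $g^n_d$ with $d = d_n$.
\end{lemma}
\begin{proof}
Take $j = \lfloor g/(n+1) \rfloor$ in the existence theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:existence} and Theorem~\ref{T:linear series}, $\#C(\FF_p) \leq B(n,d_n)$; this is \eqref{eq:main precise}. Substituting $\lfloor g/(n+1) \rfloor \geq (g-n)/(n+1)$ gives
\[
\#C(\FF_p) \leq p + 2 + \frac{p-1}{n+1} + \left( n + \frac{p-1}{n+1} \right) g.
\]
Now take $n = \lfloor \sqrt{p} \rfloor$, so that $0 < n+1-\sqrt{p} < 1$. Then $(p-1)/(n+1) < \sqrt{p}$ and
\[
n + \frac{p-1}{n+1} = 2\sqrt{p} - 1 - \frac{1 - (n+1-\sqrt{p})^2}{n+1} < 2\sqrt{p}-1,
\]
which proves \eqref{eq:main}.
\end{proof}

We next give a case of equality in \eqref{eq:main precise}. Here the bounds of Serre and Ihara are $56$ and $54$, and the St\"ohr--Voloch bound for the canonical series is $56$. The example is Wiman's sextic, whose reductions have been used as a source of curves with many points by Kawakita \cite{kawakita}.

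\begin{lemma} \label{L:genus 6}
We have $N_{13}(6) = 50$.
\end{lemma}
\begin{proof}
For $p=13$ and $g=6$, we have $d_2 = 6$ and $B(2,6) = 50$, so $N_{13}(6) \leq 50$.

For the reverse inequality, let $e_1,e_2,e_3$ be the elementary symmetric polynomials in $u,v,w$, and let $D$ be the plane cubic over $\FF_{13}$ defined by $G = 2e_1^3 - 5e_1e_2 - 9e_3$. We have
\[
G(1+a,\, 1+b,\, 1-a-b) = 24(a-3b)(a-9b) + 9ab(a+b).
\]
The two terms on the right are coprime. Hence $D$ is geometrically irreducible, and its only singularity is a node at $(1:1:1)$ with rational branches. From
\[
G(0,v,w) = (v+w)\bigl(2(v+w)^2 - 5vw\bigr)
\]
we see that $u/v$ and $u/w$ have simple zeros at $(0:1:-1)$. By symmetry, $v/w$ has a simple zero at $(1:0:-1)$. Adjoining square roots of $u/w$ and $v/w$ thus defines a geometrically irreducible cover $C$ of degree $4$ of the normalization of $D$.

The elements $-3,-1,3,4$ are squares in $\FF_{13}$, so we find the following rational points on $C$.
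\begin{itemize}
\item
There are four over each of the two branches of the node.
\item
There are four over each of the three permutations of $(1:1:-3)$ and each of the six permutations of $(1:3:4)$.
\item
There are two over each of the three permutations of $(0:1:-1)$.
\end{itemize}
This gives $\#C(\FF_{13}) \geq 8+36+6 = 50$. The curve $C$ is birational to the plane sextic $G(x^2,y^2,z^2) = 0$, which is singular at the four points $(\pm 1: \pm 1: 1)$, so its genus is at most $6$. By Serre's bound, a curve of genus at most $5$ has at most $49$ points. Hence the genus is exactly $6$.
\end{proof}

\section{Extreme Weil polynomials}
\label{sec:extreme}

We conclude with the consequences for the defect and for relative class numbers.

\begin{corollary} \label{C:defect}
The defect of a curve of genus $g$ over $\FF_p$ is greater than $\theta_p g - \sqrt{p} - 1$. In particular, if $g \geq (\sqrt{p}+1)/\theta_p$, then the isogeny class with Weil polynomial $(T^2+mT+p)^g$ contains no Jacobian.
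\end{corollary}
\begin{proof}
Subtract \eqref{eq:main} from $p+1+mg$. A curve with the indicated Weil polynomial would have defect $0$.
\end{proof}

\begin{remark}
The quantity $\theta_p$ is rarely small. For fixed $\epsilon > 0$, the primes $p \leq x$ with $\theta_p < \epsilon$ lie in $O(\sqrt{x})$ intervals of length $O(\epsilon \sqrt{x})$. By the Brun--Titchmarsh inequality, they have upper density $O(\epsilon)$ among all primes. Consequently, for any function $\omega(p)$ tending to infinity, the following holds for a set of primes of density $1$: every curve of genus $g \geq \omega(p)\sqrt{p}$ has defect at least $\theta_p g/2$.
\end{remark}

Let $F$ be the function field of $C$ and let $F' = F \cdot \FF_{p^2}$. The relative class number $h_{F'}/h_F$ is the order of the quadratic twist of the Jacobian of $C$, and so is at least $(p+1-m)^g$ by a theorem of Aubry--Haloui--Lachaud \cite{ahl}. For $p = 2,3$ this lower bound is $1$, and finding the cases of equality is part of the relative class number one problem solved in \cite{part1}. For the other primes we have the following.

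\begin{corollary} \label{C:relative}
If $p \geq 5$ and $h_{F'}/h_F = (p+1-m)^g$, then $g < (\sqrt{p}+1)/\theta_p$.
\end{corollary}
\begin{proof}
We may assume that $g \geq 1$. Write the Weil polynomial of $C$ as $\prod_{i=1}^g (T^2 - x_i T + p)$ with $x_i \in [-2\sqrt{p}, 2\sqrt{p}]$, and put $y_i = x_i + m + 1$. The $y_i$ are positive and are the roots of a monic integer polynomial, so $\prod_i y_i \geq 1$. Let $s_j$ be their $j$-th elementary symmetric function. By the inequality of arithmetic and geometric means, $s_j \geq \binom{g}{j}$. Put $c = p-m$, which is positive because $p \geq 5$. Then
\[
\frac{h_{F'}}{h_F} = \prod_{i=1}^g (p+1+x_i) = \sum_{j=0}^g s_j c^{g-j} \geq (c+1)^g,
\]
and equality forces $s_1 = g$. In that case $\sum_i x_i = -mg$, so $C$ has defect $0$ and Corollary~\ref{C:defect} applies.
\end{proof}

\end{document}
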